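\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BK}{\mathbb K}
\newcommand{\BR}{\mathbb R}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fr}{\mathfrak}
\newcommand{\ep}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title[Functorial lifting from $F_4$ to $E_6$]{A relative trace formula and the functorial lifting from $F_4$ to $E_6$}
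\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; 11F72}
\keywords{relative Langlands duality, fundamental lemma, functoriality}

\begin{abstract}
We prove the fundamental lemma, for the full spherical Hecke algebra and in large residue characteristic, for the comparison between the Shalika type period of $E_6$ and the Kuznetsov formula of $F_4$. This comparison is an exceptional case of a conjecture of Mao--Wan--Zhang. We deduce that over a totally real field every globally generic Maass cusp form on $F_4$ with regular spectral parameters has a weak functorial lift to $E_6$. If the lift is not Eisenstein, it can be taken cuspidal and generic with nonzero period, and we obtain an identity between the periods on the two groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A comparison predicted by BZSV duality}
The relative Langlands duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BSV} attaches to a period on a reductive group $G$ a dual quadruple, which contains a subgroup $\hat G'\subset\hat G$. Suppose that the dual quadruple involves no symplectic representation. Mao, Wan and Zhang conjectured \cite[Conjecture 1.9]{MWZ} that the relative trace formula built from the period and a suitable Whittaker period can then be compared with the Kuznetsov formula of $G'$. They proved the fundamental lemma and the $p$-adic transfer in six cases with $G'=\mathrm{SL}_2$. The purpose of such a comparison is to lift automorphic forms from $G'$ to $G$ and to compute their periods. We carry this out for the inclusion $F_4\subset E_6$.

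Let $G$ be the split adjoint group of type $E_6$, with a pinning $(B=TU,\{x_{\pm j}\})$ numbered as in Bourbaki, and let $\sigma$ be the diagram involution. Let $LV$ be the parabolic subgroup with $V\subset U^-$ whose Levi factor has simple roots $\alpha_1,\alpha_3,\alpha_5,\alpha_6$. The elements $x_j(s)x_{-\sigma j}(-s)$, $j=1,3,5,6$, generate a subgroup $H_0\simeq\mathrm{PGL}_3$ of $L$. It is the image of $\{(h,{}^th^{-1})\}\subset\mathrm{SL}_3\times\mathrm{SL}_3$. Put $H=H_0\ltimes V$.

We have $V/[V,V]=\mathbb G_a\oplus\mathrm{Mat}_{3\times3}$, and $H_0$ acts on the second summand by conjugation. The first coordinate and the trace give homomorphisms $v_2,v_4:H\to\mathbb G_a$, normalized by $v_j(x_{-j}(s))=s$. Let $u_j$ be the simple root coordinates on $U$. Given a nontrivial additive character $\psi$, put
$$\xi=\psi(v_2+v_4)\ \text{ on }H,\qquad \xi_U=\psi(u_1+\dots+u_6)\ \text{ on }U.$$
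The pair $(H,\xi)$ is the analogue for $E_6$ of the Shalika model. Its dual group is $\hat G'=\hat G^\sigma$, of type $F_4$. Let $G'$ be the split group $F_4$, and write $r$ for the maps induced by $\hat G'\subset\hat G$ on Hecke algebras and on Satake parameters.

Let $k$ be a number field with adele ring $\BA$, and write $[G]=G(k)\backslash G(\BA)$. For a Schwartz function $f$ on $G(\BA)$, with kernel $K_f(x,y)=\sum_{\gamma\in G(k)}f(x^{-1}\gamma y)$, define
$$I(f)=\int_{[H]}\int_{[U]}K_f(h,u)\xi(h)^{-1}\xi_U(u)\,du\,dh.$$
The same formula on $G'$, with the opposite maximal unipotent subgroup and its standard generic character in place of $(H,\xi)$, is the Kuznetsov formula $J(f')$. The maximal torus $T'$ of $G'$ can be identified with a complement of $T\cap H$ in $T$. Over a local field $F$ the regular orbital integrals are
$$O(a,f)=\int_{H(F)}\int_{U(F)}f(hau)\xi(h)\xi_U(u)\,du\,dh,\qquad a\in T'(F),$$
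and similarly $O'(a,f')$. We say that $f$ and $f'$ \emph{match} if $O(a,f)=O'(a,f')$ for all $a$.

\subsection{The main results}

\begin{thm}\label{FL}
There is a constant $p_0$ with the following property. Let $F$ be a non-archimedean local field of residue characteristic greater than $p_0$, and let $\psi$ have conductor $\CO=\CO_F$. Give the groups of $\CO$-points volume one. Then every $f$ in the spherical Hecke algebra of $G(F)$ matches $r(f)$.
\end{thm}

Let $k$ be totally real. We call a cuspidal representation $\pi$ of $G'(\BA)$ a \emph{regular Maass form} if at each real place $\pi_v$ is spherical and its spectral parameter $s_v$ is regular, meaning that $\pair{s_v,\check\alpha}\neq0$ for every root $\alpha$. There is no condition at the finite places and no temperedness assumption. A family of Satake parameters for $G$ is \emph{Eisenstein} if it agrees almost everywhere with that of a representation induced from a cuspidal representation of a proper Levi subgroup. For a cuspidal $\Pi$ put
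$$I_\Pi(f)=\sum_\phi\int_{[H]}(\Pi(f)\phi)\,\xi^{-1}\cdot\overline{\int_{[U]}\phi\,\xi_U^{-1}},$$
where $\phi$ runs over an orthonormal basis. Define $J_\pi(f')$ in the same way.

\begin{thm}\label{main}
Let $k$ be totally real and let $\pi$ be a globally generic regular Maass form on $F_4(\BA)$.
\begin{enumerate}
\item There is an automorphic representation $\Pi$ of $G(\BA)$ whose Satake parameter is the image under $r$ of that of $\pi$ at almost all places.
\item Suppose that this family of parameters is not Eisenstein. Then $\Pi$ can be chosen cuspidal, globally generic, spherical with parameter $s_v$ at each real place, and with nonzero $(H,\xi)$-period. Moreover, for the matching functions described in Section \ref{sec global},
\begin{equation}\label{identity}
\sum_{\Pi'}I_{\Pi'}(f)=\sum_{\pi'}J_{\pi'}(f'),
\end{equation}
and they can be chosen so that both sides are nonzero. The sums run over the cuspidal spectrum of $G$ and the discrete spectrum of $G'$, restricted to the representations that agree with $\Pi$ and $\pi$ outside a sufficiently large finite set of finite places.
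\end{enumerate}
\end{thm}

\begin{rmk}
The right side of \eqref{identity} is the quantity evaluated by the conjecture of Lapid and Mao \cite{LM}. So \eqref{identity} reduces the period formula \cite[Conjecture 1.8]{MWZ}, summed over the near equivalence class, to that conjecture for $F_4$. We do not prove smooth transfer for arbitrary test functions. This is the reason for the archimedean hypotheses in Theorem \ref{main}.
\end{rmk}

\subsection{Earlier work and the method}
The analogous comparison for $\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}$ was introduced for $n=2$ by Friedberg and Jacquet \cite{FJ}. Its fundamental lemma was recently proved for all $n$ by Mao and Wan \cite{MW}. Wan \cite{W} studies a different comparison, which reduces non-tempered models to tempered ones. Our model is already tempered. The lifting from $F_4$ to $E_6$ is also predicted by twisted endoscopy, but we know of no earlier proof of it for Maass forms.

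To prove Theorem \ref{FL} we deform $\CO=\BF_q[[t]]$ to $\BF_q[[t,\ep]]$. A generic deformation of a point of $G(\CO)$ meets the boundary of the open cell transversally, where only rank one geometry is visible. This gives a formula for the orbital integrals which involves only the root datum of $G'$. The idea of counting points by integrating over an auxiliary local field comes from Batyrev \cite{Ba}, and Groechenig, Wyss and Ziegler \cite{GWZ} applied it to the endoscopic fundamental lemma. Deforming Kloosterman integrals to products of rank one sums goes back to Ng\^o \cite{Ng}. Our coordinates are modelled on those of \cite{FKMM}, and the vanishing argument in Section \ref{sec FL} on the cleanness theorem of \cite{FGV}.

At the real places we use the multi-time wave equation of Semenov-Tian-Shansky \cite{STS}. The global argument uses the multipliers of Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}.

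\subsection{Organization of the paper}
Section \ref{sec models} describes the models in codimension one. In Section \ref{sec measure} we compare two measures on a double coset space over $\BF_q[[t,\ep]]$, and in Section \ref{sec FL} we deduce Theorem \ref{FL}. Section \ref{sec real} constructs matching functions at the real places. Section \ref{sec open} shows that test functions supported in the open cell suffice at the remaining places. Theorem \ref{main} is proved in Section \ref{sec global}.

\section{The models in codimension one}\label{sec models}
In this section we set up a common notation for two kinds of models.
\begin{itemize}
\item Model S is the pair $(G,H)$ of the introduction.
\item In Model W, $G$ is split adjoint of type $E_6$ or $F_4$, and $\sigma=1$, $L=T$, $H_0=1$, $H=V=U^-$. The $v_j$ are the simple root coordinates on $U^-$, and $\xi=\psi(\sum v_j)$.
\end{itemize}
Let $Z$ be the center of $L$ and $T_H=T\cap H$. Fix a decomposition $T=T_H\times T'$, and write $\lambda^\flat$ for the projection of a cocharacter $\lambda$ to $T'$. The characters of $T'$ are the $\sigma$-invariant characters of $T$. For a $\sigma$-orbit $i$ of nodes put
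$$\alpha_i'=\sum_{j\in i}\alpha_j,\qquad\check\alpha_i'=\check\alpha_j^\flat\quad(j\in i).$$
These are the simple roots and coroots of an adjoint group $G'$, which is $F_4$ in Model S and $G$ in Model W. Its Weyl group is $W'=W^\sigma$, and its coroots are the projections of the coroots of $G$. The half sums of positive roots of $G$ and $G'$ are equal, since both take the value $1$ on each $\check\alpha_j$. We denote them by $\rho$. We write $x\le y$ if $y-x$ is a nonnegative real combination of simple coroots.

Multiplication identifies $H\times T'\times U$ with an open set $G^\circ\subset G$. Writing $g=hau$, we regard $a$, $u_j$ and $v_j$ as functions on $G^\circ$. Put $(u_i^+,u_i^-)=(u_j,v_j)$ if $i=\{j\}$, and $(u_i^+,u_i^-)=(u_j,u_{\sigma j})$ if $i=\{j,\sigma j\}$ with $j<\sigma j$.

Let $P_i\supset B$ be the parabolic subgroup attached to $i$, and put $G^1=\bigcup_iHP_i$ and $D_i=HP_i\setminus G^\circ$. For a local Artin algebra $\Lambda$, an \emph{$i$-arc} is a point of $G^1(\Lambda[[\tau]])$ under which $D_i$ pulls back to the divisor $\tau=0$.

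\begin{lem}\label{arcs}
The complement of $G^1$ has codimension at least two, and the $D_i$ are disjoint smooth divisors in $G^1$. Moreover:
\begin{enumerate}
\item On an $i$-arc we have $a\in\check\alpha_i'(\tau)T'(\Lambda[[\tau]])$. The functions $u_i^\pm$ have simple poles, the other $u_{i'}^\pm$ are regular, and $u_i^+u_i^-\alpha_i'(a)=-1$ at $\tau=0$.
\item For fixed $a$ as in (1), the residue of $u_i^+$ is a bijection from the set of $(H\times U)(\Lambda[[\tau]])$-orbits of $i$-arcs to $\Lambda^\times$.
\item The group $(HZ\times B)(\Lambda[[\tau]])$ is transitive on $i$-arcs.
\end{enumerate}
\end{lem}

\begin{proof}
An irreducible divisor in $G\setminus G^\circ$ cannot be stable under all the $P_i$, so it meets some $HP_i$. The group $H\cap P_i$ is $T_HU_{-\alpha_j}$ if $i=\{j\}$, and is a Levi subgroup $\mathrm{GL}_2$ of $H_0$ otherwise. So a point of $HP_i$ over a local ring can be written $hmtn$, with $h\in H$, $t\in T$, $n$ in the unipotent radical of $P_i$, and $m=\left(\begin{smallmatrix}m_1&m_2\\m_3&m_4\end{smallmatrix}\right)$ in the $\mathrm{SL}_2$ of the node $j$. The locus $D_i$ is given by $m_1=0$, and it is a single $H\times B$-orbit. Away from it,
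$$m=x_{-j}(m_3/m_1)\,\check\alpha_j(m_1)\,x_j(m_2/m_1).$$
If $\sigma j=j$, the first factor lies in $H$. Otherwise it lies in $H_0\,x_{\sigma j}(m_3/m_1)$. Hence $a$ is the projection of $\check\alpha_j(m_1)t$. Up to regular functions, $u_i^+=\alpha_j(t)^{-1}m_2/m_1$, and $u_i^-$ is $m_3/m_1$ in the first case and $\alpha_{\sigma j}(t)^{-1}m_3/m_1$ in the second. Since $m_2m_3=-1$ on $D_i$, this proves (1). It also shows that the orbits $D_i$ are distinct.

The same formulas show that the residues of $u_i^\pm$ determine the coset $uU(\Lambda[[\tau]])$, and that every residue of $u_i^+$ occurs. This proves (2). Finally, right multiplication by $T'$ adjusts $a$. The residue is rescaled arbitrarily by conjugation by $Z$ if $\sigma j=j$, and by right multiplication by $T_H$ otherwise. This proves (3).
\end{proof}

\section{Integration over a two dimensional local ring}\label{sec measure}
In this section $F=\BF_q((t))$. We take the characteristic large enough that the Killing form is nondegenerate and that $\exp$ identifies the nilpotent and unipotent varieties of $G$.

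Let $A=\BF_q[[t,\ep]]$, with fraction field $\BK$. Let $A_\ep$, $A_t$, $A_{t\ep}$ be obtained by inverting $\ep$, $t$, $t\ep$, and let $A_{(\ep)}$ be the localization at the prime $(\ep)$. A bar denotes reduction modulo $\ep$. Put $\fr o=\BF_q[[\ep]]$ and $E=\BF_q((\ep))$. The ring $A_\ep$ is a principal ideal domain. Its nonzero ideals are generated by the distinguished polynomials, that is, the monic $Q\in\fr o[t]$ with $\bar Q=t^{\deg Q}$.

A torsor under a connected reductive group on the punctured spectrum of $A$ extends to $A$ by \cite[Th\'eor\`eme 6.13]{CTS}. It is then trivial by the theorems of Lang and Hensel. Hence, with $S=H_0\times T'$,
\begin{equation}\label{trivial}
G(A_{t\ep})=G(A_t)G(A_\ep),\qquad S(\BK)=S(A_\ep)S(A_{(\ep)}).
\end{equation}

\subsection{The space $\CN$ and its measure}
Define
$$\CN=V(A_\ep)\backslash\big\{g\in G(A_\ep):\ g\in V(\BK)H_0(A_{(\ep)})T'(A_{(\ep)})U(\BK)\big\}/U(A_\ep).$$
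Call $g\in G(A_\ep)\cap G^\circ(\BK)$ \emph{generic} if every closed point $w$ of $\operatorname{Spec}A_\ep$ at which it leaves $G^\circ$ is separable over $E$, and $g$ is an $i$-arc in $\tau=t-w$ there for some $i$. Let $Q_i$ be the distinguished polynomial cutting out $g^{-1}(D_i)$. Put $E_i=E[t]/Q_i$, and let $y_i\in E_i^\times$ be the class of $Q_iu_i^+$.

The group $R=H\times T'U$ acts simply transitively on $G^\circ$. Let $\CZ$ be the set of $R(A_\ep)$-orbits of generic elements. A generically trivial $R$-torsor over $A_\ep$ is trivial, so a point of $\CZ$ is the same as a finite collection of orbits of arcs. Normalize $g$ by $a=\prod\check\alpha_i'(Q_i)$. Then Lemma \ref{arcs} identifies $\CZ$ with the $E$-analytic manifold of all tuples $(Q_i,y_i)$ with $\prod Q_i$ separable. It also shows that the tangent space at $g$ is the cokernel of the infinitesimal action $\operatorname{Lie}R(A_\ep)\to\fr g(A_\ep)$.

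Give $\CZ$ the measure $\prod dQ_i\,d^\times y_i$. Here $dQ_i$ is the Haar measure on the coefficients with $\vol(\fr o)=1$, and $d^\times y=dy/|Ny|$ with $\vol(\fr o[t]/Q_i,dy)=1$. Two Vandermonde determinants cancel, so this is the measure attached to the volume form
\begin{equation}\label{form}
\prod_i\prod_{Q_i(w)=0}dw\wedge d\log y_i(w).
\end{equation}
By \eqref{trivial}, the generic part of $\CN$ is a principal $S(A)$-bundle over $\CZ$. On it $a=\gamma\prod\check\alpha_i'(Q_i)$ with $\gamma\in T'(A)$. The invariant probability measure on the fibers gives a measure $dn$ on $\CN$, carried by the generic part. Its image under $(Q,\gamma,y)$ is $dQ\,d\gamma\,d^\times y$, where $d\gamma$ has total mass one.

\subsection{A decomposition of $\CN$}
The $U$-component of $g$ defines a class in
$$\mathcal T^+=U(A_{(\ep)})\backslash U(\BK)/U(A_\ep)=U(A_t)\backslash U(A_{t\ep})/U(A_\ep).$$
Likewise the $V$-component defines a class in $\mathcal T^-=V(A_\ep)\backslash V(A_{t\ep})/V(A_t)$. These sets classify $U$-torsors and $V$-torsors on the punctured spectrum. For each class choose a representative $\eta^\pm$ over $A_{t\ep}$. By \eqref{trivial} we can write
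$$g^+=b^+\eta^+,\qquad g^-=\eta^-b^-,\qquad g^\pm\in G(A_\ep),\ b^\pm\in G(A_t).$$
By the Iwasawa decomposition we can make these choices so that $\bar b^+=t^{\nu}$ for a cocharacter $\nu=\nu(\eta^+)$, and $\bar b^-\in L(F)$. In Model W we take $\bar b^-=t^{\nu(\eta^-)}$. For the trivial classes all these elements are taken to be $1$.

\begin{lem}\label{defect}
We have $\nu(\eta^+)\ge0$, with equality only for the trivial class. Likewise $\val\omega(\bar b^-)\ge0$ for every dominant character $\omega$ of $L$, and equality holds for all $\omega$ only for the trivial class.
\end{lem}

\begin{proof}
Let $e$ be a highest weight vector of dominant weight $\omega$. The vector $g^+e=b^+e$ has coordinates in $A_\ep\cap A_t=A$, and it reduces to $t^{\pair{\omega,\nu}}e$. So $\nu\geq0$. If $\nu=0$, this vector is unimodular, and for regular $\omega$ it defines an $A$-point of $G/B$. After left multiplication by $G(A)$, both $g^+$ and $b^+$ then lie in $B$. Their common $T$-component lies in $T(A)$, so $\eta^+$ is trivial. The proof for $\eta^-$ is the same, with $LV\backslash G$ in place of $G/B$.
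\end{proof}

Let $\CN_\eta\subset\CN$ be the part with invariants $\eta=(\eta^-,\eta^+)$. Since $G(A_\ep)\cap G(A_{(\ep)})=G(A)$, its points are represented exactly by the elements
\begin{equation}\label{param}
g=g^-\kappa g^+=\eta^-(b^-\kappa b^+)\eta^+,\qquad\kappa\in G(A),\quad\bar b^-\bar\kappa\bar b^+\in G^\circ(F).
\end{equation}
The last condition holds for almost all $\kappa$. Put $c_0=q^{\dim S-\dim G}\,\#G(\BF_q)/\#S(\BF_q)$.

\begin{prop}\label{measure}
There are positive numbers $c(\eta^\pm)$, equal to $1$ for the trivial classes, such that $dn|_{\CN_\eta}$ is $c_0\,c(\eta^-)c(\eta^+)$ times the image under \eqref{param} of the Haar probability measure of $G(A)$. The number $c(\eta^+)$ depends only on $G$ and $\eta^+$, and not on the model.
\end{prop}

\subsection{The proof of Proposition \ref{measure}}
Equip $\fr d=\fr g(A)\oplus\fr g(A)$ and $\fr w=\fr l\oplus\fr t$ with the difference of the Killing forms on the two summands. For an $\BF_q$-subspace $\fr s\subset\fr w$ put
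$$\fr r(\fr s)=\fr d\cap\big(\Ad(g^-)^{-1},\Ad(g^+)\big)\big((\fr s+(\fr v\oplus\fr u))\otimes\BK\big).$$
One gets the same module using $b^\pm$ in place of $g^\pm$. It is reflexive, hence free, and $\fr r(\fr s)^\perp=\fr r(\fr s^\perp)$. Put $\fr n=\fr r(0)$ and $\fr q=\fr r(\fr w)$. The natural injections
$$\fr r(\fr s)/\fr n\to\fr s(A),\qquad\fr d/\fr q\to\fr n^*$$
are isomorphisms on the punctured spectrum. Let $e(\fr s)$ and $e'$ be their colengths. The integer $e(\fr w)+e'$ is a sum $e^-+e^+$ of contributions from the two summands of $\fr d$. We will show that $c(\eta^\pm)=q^{-e^\pm/2}$ works. These numbers clearly have the last property in the proposition.

Fix $\kappa$ as in \eqref{param}. The kernel $\fr m$ of the infinitesimal action $\fr d\to\fr g(A)$ at $\kappa$ is Lagrangian. Fix $N$ large, and embed $t^N\fr w(A)$ in $\fr d$, and the congruence subgroup $S(t^NA)$ in $G(A)^2$, by means of $b^\pm$. Put $\fr s_0=\operatorname{Lie}S$ and
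$$C(\fr s)=\fr d/(\fr m+\fr r(\fr s)),\qquad C_N(\fr s)=\fr d/(\fr m+\fr n+t^N\fr s(A)).$$
For $\fr s=\fr s_0$ and $\fr s=\fr s_0^\perp$ these are cokernels of maps of free $A$-modules which are invertible at $(\ep)$. So they are free of finite rank over $\fr o$.

\medskip
\emph{Step 1: the Haar measure in a chart.} Let $\Gamma=\exp(\fr n)\rtimes S(t^NA)$. Its orbits on the elements $\kappa$ in \eqref{param} are the points of $S(t^NA)\backslash\CN_\eta$. Choose $X_1,\dots,X_l\in\fr g(A)$ lifting a basis of $C_N(\fr s_0)$. Choose a power series $\kappa(z)$ with values in $G$ and coefficients in $A$, with $\kappa(0)=\kappa$ and linear term $\sum z_iX_i$.

Let $\Gamma(\ep)$ be the kernel of reduction on $\Gamma$. The graded pieces of its $\ep$-adic filtration are copies of $(\fr n+t^N\fr s_0(A))/\ep$, which has complement $\sum\BF_q\bar X_i$ in $\fr g(\CO)$. So the action map
$$\Gamma(\ep)\times(\ep\fr o)^l\to\{\kappa'\in G(A):\bar\kappa'=\bar\kappa\},\qquad(\gamma,z)\mapsto\gamma\cdot\kappa(z),$$
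is an affine bijection at each step of the filtration. It is therefore a bijection preserving the probability measures.

The group $\bar\Gamma$ acts freely on the orbit of $\bar\kappa$. It has the same volume as its Lie lattice, because $\exp$ has Jacobian one on a unipotent group. So the orbit has volume $q^{-l}$ for an integral gauge form on $G$. Hence, in the chart $z\in(\ep\fr o)^l$, the image of the Haar probability measure is $q^{\dim G}\#G(\BF_q)^{-1}dz$.

\medskip
\emph{Step 2: the measure $dn$ in the chart.} We first note that almost every $z$ gives a generic element. The $X_i$ span $C_N(\fr s_0)$ throughout the chart. So the map sending $(z,w)$ and a $1$-jet of $R$ to the translated $1$-jet of $g^-\kappa(z)g^+$ at $t=w$ is a submersion of rigid spaces. The jets which are based outside $G^1$ or are tangent to some $D_i$ form an invariant closed set of codimension at least two. The pairs $(z,w)$ giving such jets therefore form an analytic set of dimension less than $l$. It is finite over the chart, and its image has measure zero.

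At a generic point, $S(t^NA)\backslash\CN$ is a principal $S(A/t^N)$-bundle over $\CZ$. Its tangent space is the middle term, for $\fr s=\fr s_0$, of
\begin{equation}\label{tangent}
0\to\fr s(A/t^N)\otimes E\to C_N(\fr s)\otimes E\to C(\fr s)\otimes E\to0.
\end{equation}
Give $\fr s(A/t^N)$ volume one, and use \eqref{form} on the last term. By Step 1, the ratio of $dn$ to the image of the Haar measure is $c_0\vol C_N(\fr s_0)$. It remains to compute this volume for generic $\kappa$.

\medskip
\emph{Step 3: deformation of $\fr s$.} Let $\fr S$ be the variety of subspaces $\fr s=\fr h_\varsigma\oplus\fr t_1$ such that $\fr s+(\fr v\oplus\fr u)$ maps isomorphically to the tangent space of $G$ at $1$. Here $\fr t_1\subset\fr z\oplus\fr t$ is any subspace of half dimension. In Model S, $\fr h_\varsigma=\{(X,-\varsigma\,{}^tX):X\in\fr{sl}_3\}$ with $\varsigma\in\mathbb G_m$, and in Model W, $\fr h_\varsigma=0$. The variety $\fr S$ is smooth and geometrically irreducible. It contains $\fr s_0$ and is stable under $\fr s\mapsto\fr s^\perp$.

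Each $\fr s+(\fr v\oplus\fr u)$ is stable under $HZ\times B$. The determinant of its infinitesimal action on $G$ is thus a semi-invariant, whose character does not depend on $\fr s$. So this determinant is independent of $\fr s$ up to a unit on $\fr S$. It follows that the $C_N(\fr s)$ form a vector bundle on $\fr S\otimes\fr o$.

Let $E'$ be a splitting field of $\prod Q_i$. Then $C(\fr s)\otimes E'$ is a direct sum of local cokernels indexed by the roots $w$. Fix an $i$-arc over $\BF_q$ for each $i$. By Lemma \ref{arcs}(3), an element of $(HZ\times B)(E'[[t-w]])$ identifies the cokernel at $w$ with the base change of the cokernel of the fixed arc. It does so for all $\fr s$ simultaneously. Declare the $\BF_q$-rational bases of the latter cokernels to have volume one. This defines a norm on the determinant of $C(\fr s)\otimes E$, hence a Haar measure.

For $\fr s=\fr s_0$ this measure is that of \eqref{form}. Indeed the identifications change the local coordinates $(w,y_i(w))$ only by multiplying $y_i(w)$ by functions of the roots.

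By \eqref{tangent}, we have identified the line bundle $\det C_N$ on $\fr S\otimes E'$ with the pullback of a line bundle on $\fr S$. The divisor of this identification on $\fr S\otimes\CO_{E'}$ is a multiple of the special fiber, which is irreducible. Hence $\vol C_N(\fr s)$ is the same for all $\fr s\in\fr S(\BF_q)$.

\medskip
\emph{Step 4: duality.} The form on $\fr d$ and the residue give a perfect pairing between $C(\fr s)\otimes E$ and $C(\fr s^\perp)\otimes E$. It is a sum of local pairings preserved by $HZ\times B$, so the measures of Step 3 are dual to each other. The dual lattice of $C(\fr s)=\operatorname{coker}(\fr r(\fr s)\to\fr m^*)$ is
$$\operatorname{Ext}^1_A(C(\fr s),A)=\operatorname{coker}(\fr m\to\fr r(\fr s)^*).$$
It contains $C(\fr s^\perp)$, and the colength $e''$ equals that of $\fr d/\fr r(\fr s^\perp)$ in $\fr r(\fr s)^*$. To compute it, compare the exact sequences
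$$0\to\fr q/\fr r(\fr s^\perp)\to\fr d/\fr r(\fr s^\perp)\to\fr d/\fr q\to0,$$
$$0\to\fr s^*(A)\to\fr r(\fr s)^*\to\fr n^*\to\operatorname{Ext}^1_A(\fr r(\fr s)/\fr n,A)\to0.$$
The first terms differ by colength $e(\fr w)-e(\fr s^\perp)$, and the third terms by $e'$. The Ext group has length $e(\fr s)$, by local duality. So $e''=e(\fr w)+e'-e(\fr s)-e(\fr s^\perp)$. Also $\vol C_N(\fr s)=q^{-e(\fr s)}\vol C(\fr s)$ by \eqref{tangent}. Therefore
$$\vol C_N(\fr s)\cdot\vol C_N(\fr s^\perp)=q^{-e(\fr w)-e'}.$$
The two factors are equal by Step 3. This proves the proposition.\qed

\section{The proof of the fundamental lemma}\label{sec FL}
We keep the notation of Section \ref{sec measure}, and let $\psi$ be any character of $F$ of conductor $\CO$. We will evaluate one integral over $\CN$ in two ways.

\subsection{The orbital integrals as measures}
For $\phi\in C_c^\infty(T'(F))$ put $\Xi_\phi(hau)=\xi(h)\phi(a)\xi_U(u)$. For $f$ in the spherical Hecke algebra $\CH$ of $G(F)$, define the measure $\Omega(f)$ on $T'(F)$ by
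$$\Omega(f)(\phi)=c_0\int_{G(F)}f\,\Xi_\phi=\int_{T'(F)}O(a,f)\phi(a)|a^{2\rho}|\,da.$$
The constant is correct because $G^\circ(\CO)$ has volume $c_0^{-1}$. We must show that $\Omega(f)=\Omega'(r(f))$.

Identify $\CH$ with the representation ring of $\hat G$, and let $\chi_\lambda$ be the irreducible character of highest weight $\lambda$. We normalize this so that $\chi_\lambda$ has leading double coset $G(\CO)t^{-\lambda}G(\CO)$. The sign does not affect $r$, since all representations of $F_4$ are self-dual. The Casselman--Shalika formula \cite{CS} says that
$$\int_{U(F)}\chi_\lambda(t^{-\lambda_1}u)\xi_U(u)\,du=q^{-\pair{\rho,\lambda}}\delta_{\lambda\lambda_1}.$$
Let $\lambda,\mu$ be dominant, \emph{with $\mu=0$ in Model S}. The Iwasawa decomposition gives
\begin{equation}\label{CS}
\Omega(\chi_\mu\chi_\lambda)(\phi)=c_0\,q^{\pair{\rho,\lambda+\mu}}\int_{G(\CO)}\Xi_\phi(t^{-\mu}\kappa t^{-\lambda})\,d\kappa.
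\end{equation}
The integral on the right vanishes if $\lambda$ or $\mu$ is not dominant, by invariance under $U(\CO)$ or $V(\CO)$. Writing $\lambda_j=\pair{\alpha_j,\lambda}$, we have
$$\Xi_\phi(t^{-\mu}gt^{-\lambda})=\phi(at^{-\lambda^\flat-\mu})\,\psi\Big(\sum t^{\lambda_j}u_j+\sum t^{\mu_j}v_j\Big).$$

\subsection{An integral depending only on $G'$}
Define $\theta$ on $F((\ep))\supset\BK$ as follows. If $x=x_0+x_1$ with $x_0\in A_\ep$ and $x_1\in F[[\ep]]$, put $\theta(x)=\psi(\bar x_1)$. Otherwise put $\theta(x)=0$. This is well defined because $A_\ep\cap F[[\ep]]=A$. Put $\lambda_0=\lambda^\flat+\mu$ and consider
\begin{equation}\label{big}
\mathcal I(\phi)=\int_\CN\phi(\bar at^{-\lambda_0})\prod\theta(t^{\lambda_j}u_j)\prod\theta(t^{\mu_j}v_j)\,dn.
\end{equation}
By Lemma \ref{arcs}(1), after rescaling $y_i$ by a power of $t$, this equals
\begin{equation}\label{universal}
\int\phi(\bar at^{-\lambda_0})\prod_i\Big(\int_{E_i^\times}\theta\Big(\frac y{Q_i}\Big)\theta\Big(\frac{c_i/y}{Q_i}\Big)d^\times y\Big)\,d\gamma\,dQ,
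\end{equation}
where $a=\gamma\prod\check\alpha_i'(Q_i)$ and
$$c_i=-t^{\pair{\alpha_i',\lambda_0}}\alpha_i'(\gamma)^{-1}\prod_{i'\ne i}Q_{i'}^{-\pair{\alpha_i',\check\alpha_{i'}'}}.$$
The expression \eqref{universal} depends only on $\lambda_0$ and the root datum of $G'$. We denote it by $\mathcal I_{\lambda_0}(\phi)$.

\begin{lem}
The integral \eqref{big} converges absolutely.
\end{lem}

\begin{proof}
Only finitely many degrees $d_i=\deg Q_i$ occur. If $\theta(y/Q_i)\ne0$, then $y\in\fr o[t]/Q_i$. So the inner integral of absolute values in \eqref{universal} is at most
$$[\CO_{E_i}:\fr o[t]/Q_i]\cdot(1+\val Nc_i)^{d_i}.$$
Write $Q_i$ as the characteristic polynomial of a topologically nilpotent element $w$ of an \'etale algebra $E_i$ of degree $d_i$. The index times $dQ_i$ then becomes $|\operatorname{disc}E_i|\,dw/\#\operatorname{Aut}E_i$, where $\vol(\CO_{E_i},dw)=1$. The sum of $|\operatorname{disc}E_i|$ over the \'etale algebras of a given degree converges, by Serre's mass formula \cite{Se}. Finally, $\val Nc_i$ is a linear combination of valuations of roots of $Q_i$ and of differences between roots of $Q_i$ and of $Q_{i'}$, $i'\neq i$. Averaging over the translates of $w$ by $\ep\fr o$ shows that each moment of these valuations is bounded, uniformly in the algebras.
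\end{proof}

\begin{prop}\label{key}
There are elements $h^\pm_\lambda\in\chi_\lambda+\sum_{\lambda_1<\lambda}\BC\chi_{\lambda_1}$ of $\CH$, depending only on $G$ and $\lambda$, such that in each model
$$\Omega(h_\mu^-h_\lambda^+)=q^{\pair{\rho,\lambda_0}}\,\mathcal I_{\lambda_0}.$$
\end{prop}

\begin{proof}
By \eqref{param} and Proposition \ref{measure}, the contribution of $\CN_\eta$ to \eqref{big} is
\begin{equation}\label{piece}
c_0\,c_\mu(\eta^-)c_\lambda(\eta^+)\int_{G(\CO)}\Xi_\phi\big(t^{-\mu}\bar b^-\kappa\,t^{\nu(\eta^+)-\lambda}\big)\,d\kappa,
\end{equation}
where $c_\lambda(\eta^+)=c(\eta^+)\prod\theta(t^{\lambda_j}u_j(\eta^+))$, and $c_\mu(\eta^-)$ is defined likewise. Put
$$h_\lambda^+=\sum_{\eta^+}c_\lambda(\eta^+)\,q^{\pair{\rho,\nu(\eta^+)}}\chi_{\lambda-\nu(\eta^+)},$$
summed over the classes with $\lambda-\nu(\eta^+)$ dominant. The sum converges absolutely because \eqref{big} does, and it has the required form by Lemma \ref{defect}. Define $h^-_\mu$ in the same way from Model W. In that model the proposition now follows from \eqref{CS}.

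In Model S we have $\mu=0$ and $h_0^-=1$. We must show that \eqref{piece} vanishes for nontrivial $\eta^-$. Suppose that it does not vanish. By invariance under $V(\CO)$, the linear forms $v_2\circ\Ad(\bar b^-)$ and $v_4\circ\Ad(\bar b^-)$ are integral. They are a scalar and a $3\times3$ matrix. Their determinants are the values at $\bar b^-$ of characters of $L$ which restrict to $-\alpha_2$ and $-3\alpha_4$ on $Z$. A dominant character $\omega$ of $L$ restricts on $Z$ to a nonnegative combination of $\alpha_2$ and $\alpha_4$. Hence $\val\omega(\bar b^-)\le0$, and $\eta^-$ is trivial by Lemma \ref{defect}.
\end{proof}

Taking $\lambda=0$ already proves the fundamental lemma for the unit element over $\BF_q((t))$.

\subsection{The full Hecke algebra}
Consider the formal series
$$\Sigma(f)=\sum_{\nu\in X_*(T')}q^{-\pair{\rho,\nu}}\,\Omega(f)\big(t^{-\nu}T'(\CO)\big)\,e^\nu.$$
For $\kappa\in G(\CO)\cap G^\circ(F)$, the valuation of $a(\kappa)$ is $d=\sum d_i\check\alpha_i'$, where $d_i\ge0$ is the intersection multiplicity of $\kappa$ with the closure of $D_i$. So by \eqref{CS}, $e^{-\lambda^\flat}\Sigma(\chi_\lambda)$ is a power series in the $e^{-\check\alpha_i'}$ with constant term $1$. For fixed $d$ the $u_j(\kappa)$ are bounded. Hence each coefficient of this series becomes constant as $\lambda\to\infty$, by which we mean that all $\lambda_j\to\infty$.

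In particular $\Omega$ is injective in Model W. Proposition \ref{key} then shows that $h_\mu^-h_\lambda^+$ depends only on $\lambda+\mu$. So $h_\lambda^+=h_\lambda^-=:h_\lambda$, and $h_\lambda h_\mu=h_{\lambda+\mu}$. This holds for both $E_6$ and $F_4$.

Now compare Model S with Model W for $F_4$, whose objects we mark with a prime. The $h_\lambda$ form a basis of $\CH$. So $r_1(h_\lambda)=h'_{\lambda^\flat}$ defines an algebra homomorphism $r_1:\CH\to\CH'$, and $\Omega=\Omega'\circ r_1$ by Proposition \ref{key}. We claim that $r_1=r$.

Write $r_1(\chi_\lambda)=\sum_{d\ge0}n_d(\lambda)\chi'_{\lambda^\flat-d}$, with $n_0=1$. From $\Sigma=\Sigma'\circ r_1$ and induction on $d$, each $n_d(\lambda)$ becomes constant as $\lambda\to\infty$. By the Weyl character formula, $e^{-\lambda^\flat}r_1(\chi_\lambda)$ then converges coefficientwise to a power series $\Psi$ with constant term $1$. Let $f=\sum f_\nu e^\nu\in\CH$. For large $\lambda$ we have $f\chi_\lambda=\sum f_\nu\chi_{\lambda+\nu}$. Applying $r_1$ and passing to the limit gives
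$$r_1(f)\Psi=\sum f_\nu e^{\nu^\flat}\Psi=r(f)\Psi.$$
This proves Theorem \ref{FL} in positive characteristic.

\subsection{Characteristic zero}
We use the transfer principle of \cite{CL}, \cite{CGH}. Consider an identity between absolutely convergent integrals of constructible motivic exponential functions with parameters, required for all additive characters of a given conductor. The principle says that, in large residue characteristic, its validity depends only on the residue field.

Our identity is $\Omega(\chi_\lambda)(\phi)=\sum_\nu m_{\lambda\nu}\Omega'(\chi'_\nu)(\phi)$, where the $m_{\lambda\nu}$ are the branching multiplicities. Let $\phi$ run over the characteristic functions of cosets of congruence subgroups of $T'(F)$, and regard $\phi$ and $\lambda$ as parameters. By \eqref{CS}, the terms are integrals of bounded functions of the required kind. By Kostant's branching formula, $m_{\lambda\nu}$ is an alternating sum of values of a vector partition function, so it is constructible in $(\lambda,\nu)$. The principle applies, and Theorem \ref{FL} follows.\qed

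\section{Matching at the real places}\label{sec real}
In this section $F=\BR$. Let $K\supset T(\{\pm1\})$ be the standard maximal compact subgroup. Let $\fr a,\fr a'$ be the Lie algebras of $T(\BR),T'(\BR)$, and give $\fr a'^*\subset\fr a^*$ the restriction of a $W$-invariant inner product. The spherical transform identifies the bi-$K$-invariant Schwartz functions with the algebra $\CM$ of $W$-invariant entire functions on $\fr a_\BC^*$ which decrease rapidly in vertical strips \cite{An}. The compactly supported functions are dense. Let $r:\CM\to\CM'$ be restriction to $\fr a'^*_\BC$.

\begin{prop}\label{real}
Let $\pi$ be a generic irreducible spherical representation of $F_4(\BR)$ with regular parameter $s_0$. There are $f_1\in C_c^\infty(G(\BR)/K)$, a Schwartz function $f_2$ on $K\backslash G(\BR)$, and functions $f_1',f_2'$ of the same kind on $G'(\BR)$, such that:
\begin{enumerate}
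\item $f_1*m*f_2$ matches $f_1'*r(m)*f_2'$ for all $m\in\CM$;
\item the Bessel distribution of $\pi$ does not vanish on $f_1'*f_2'$.
\end{enumerate}
\end{prop}

\subsection{The wave equation}
We work in Model S or in Model W for $F_4$, and take $f_1,f_2$ compactly supported. Let $m$ be a compactly supported bi-$K$-invariant distribution and let $\zeta\in T'(\{\pm1\})$. Put
$$O^m_\zeta(x)=e^{\rho(x)}O(\zeta e^x,f_1*m*f_2),\qquad\mathcal W^m(y)=e^{\rho(y)}\int_{U(\BR)}(m*f_2)(e^yu)\xi_U(u)\,du,$$
for $x\in\fr a'$ and $y\in\fr a$. Both lie in the space $\mathcal E$ of smooth functions supported in some cone $\{x\le x_0\}$. For $O_\zeta^m$ this is because the dominant characters of $a$ are regular functions on $G$.

Identify the center of the enveloping algebra with the $W$-invariant polynomials $p$. Taking radial parts gives $O_\zeta^{pm}=D_pO_\zeta^m$ for a differential operator $D_p$. It depends polynomially on the parameters of the character of $U$. When they are zero, it is given by the Harish-Chandra homomorphism. Rescaling the parameters by $T$, we see that $D_p$ is a polynomial in the $e^{-\alpha_i'}$ whose coefficients are constant coefficient operators. Its constant term is $p(-\partial)$, for a suitable sign convention in the spherical transform. The sign does not affect $r$, because $-1\in W'$.

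For the Casimir element only the simple roots contribute, and the relations used in Lemma \ref{arcs} give
$$\mathcal L_\zeta=\Delta-c_\psi\sum_i|\alpha_i'|^2\alpha_i'(\zeta)e^{-\alpha_i'},\qquad c_\psi=|\psi'(0)|^2.$$
Here we used $|\alpha_i'|^2=\sum_{j\in i}|\alpha_j|^2$. This operator is the same in the two models. The same statements hold for $\mathcal W^m$, with the operator $\Delta-c_\psi\sum|\alpha_j|^2e^{-2\alpha_j}$. We write either operator as $\mathcal L=\Delta-\sum c_ie^{-\beta_i}$. In the second case $\flat$ means the identity.

For $t\in\fr a$, let $m_t$ be the compactly supported distribution with spherical transform $|W|^{-1}\sum_we^{s(wt)}$. We write $t\to\infty$ when $t$ goes to infinity along a ray in the open dominant chamber.

\begin{lem}\label{wave}
There is an automorphism $\CV$ of $\mathcal E$, depending only on $\mathcal L$ and preserving support in each cone $\{x\le x_0\}$, with the following property. Let $U_t$ be $O_\zeta^{m_t}$ or $\mathcal W^{m_t}$, and put $g=\CV^{-1}U_0$. Then
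\begin{equation}\label{free}
U_t=\CV\Big(|W|^{-1}\sum_wg(\cdot-(wt)^\flat)\Big).
\end{equation}
Moreover $|W|\,U_t(x+t^\flat)\to g(x)$ locally uniformly as $t\to\infty$.
\end{lem}

\begin{proof}
Let $\mu$ run over the nonzero sums of the $\beta_i$. Let $\partial_\mu$ be the derivative in the direction of $\mu$, viewed as a vector by means of the inner product. Each operator $c-2\partial_\mu$ is invertible on $\mathcal E$, with inverse $\int_0^\infty e^{-c\tau}g(x+2\tau\mu)\,d\tau$. Starting from $\gamma_0=\gamma_0'=1$, define
$$(|\mu|^2-2\partial_\mu)\gamma_\mu=\sum c_i\gamma_{\mu-\beta_i},\qquad(|\mu|^2+2\partial_\mu)\gamma'_\mu=\sum c_i\gamma'_{\mu-\beta_i},$$
and put $\CV=1+\sum e^{-\mu}\gamma_\mu$ and $\mathcal U=1+\sum\gamma'_\mu e^{-\mu}$.

Apply these to a function in $\mathcal E$ and evaluate on a compact set. The terms of height $n$ consist of $e^{O(n)}$ integrals, each over a region $\sum_{l\le n}l\tau_l\le C$ of volume $C^n/n!^2$, with integrand $e^{O(n)}$. So both series converge with all derivatives.

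By construction $\mathcal L\CV=\CV\Delta$ and $\Delta\mathcal U=\mathcal U\mathcal L$. A series $\sum e^{-\mu}d_\mu$ with translation invariant $d_\mu$ commutes termwise with $\Delta$ only if it equals its constant term. Hence $\mathcal U=\CV^{-1}$ and $\CV^{-1}D_p\CV=p(-\partial)$.

Let $d(x,t)$ be the result of applying $\CV^{-1}$ to the difference of the two sides of \eqref{free}. It is $W$-invariant in $t$, vanishes at $t=0$, and satisfies $p(\partial_t)d=p(-\partial_x)d$ for all invariant $p$. Averaging a differential operator over $W$ shows that all $t$-derivatives of $d$ vanish at $t=0$. Along a line $t=\tau t_0$, the function $d$ is killed by the product of transport operators $\prod_w(\partial_\tau+\partial_{(wt_0)^\flat})$. So $d=0$.

Finally, translate \eqref{free} by $t^\flat$ and let $t\to\infty$. The terms with $w\ne1$ eventually vanish on any compact set, and the translate of $\CV$ tends to the identity.
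\end{proof}

Let $g_\zeta$ and $g_{\mathcal W}$ be the functions $g$ in the two cases, and put $\Phi(g)=\int_{H(\BR)}f_1(hg)\xi(h)\,dh$. For a suitable Haar measure $dy$, the Iwasawa decomposition gives
\begin{equation}\label{conv}
O^m_\zeta(x)=\int_{\fr a}\mathcal W^m(y)\,e^{\rho(x-y^\flat)}\int_{U(\BR)}\Phi(\zeta e^{x-y^\flat}u)\,\psi\Big(\sum e^{-\alpha_j(y)}u_j\Big)\,du\,dy.
\end{equation}
Take $m=m_t$, translate $x$ by $t^\flat$ and $y$ by $t$, and let $t\to\infty$. The support conditions $y\le y_0$ and $x-y^\flat\le x_0$ confine $y$ and $u$ to compact sets. We get
\begin{equation}\label{radiation}
g_\zeta(x)=\int_{\fr a}g_{\mathcal W}(y)\Phi_U(x-y^\flat)\,dy,\qquad\Phi_U(x)=e^{\rho(x)}\int_{U(\BR)}\Phi(e^xu)\,du.
\end{equation}
The element $\zeta$ has disappeared because it lies in $K$ and normalizes $U$. Thus \emph{$g_\zeta$ does not depend on $\zeta$}, and we can study it on the identity component.

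\subsection{An inversion formula}
For $\zeta=1$, and for $\mathcal W$, all the $c_i$ are positive. After an affine change of variables, $\mathcal L$ is then the radial Casimir operator for class one Whittaker functions. The proof of Lemma \ref{wave} shows that the operators commuting with $\mathcal L$ are determined by their constant terms. We use the following standard facts about the completed Whittaker function $K_s(x)$; see \cite{Ja} and \cite[Chapter 15]{Wa}, and \cite{Ch} for the integral representation which gives the inequality.
\begin{itemize}
\item It is entire and Weyl invariant in $s$, is never identically zero in $x$, and satisfies ${}^tD_pK_s=p(s)K_s$ and $|K_s|\le K_{\re s}$. On each cone $\{x\le x_0\}$, it and its derivatives decay faster than any exponential.
\item If $\re s$ is strictly dominant, $e^{-s(x)}K_s(x)$ is bounded and tends to $\mathbf c(s)$ as $x\to\infty$. Up to a nowhere vanishing entire factor, $\mathbf c(s)$ is $\prod_{\alpha>0}\Gamma(\pair{s,\check\alpha}/2)$ on $\fr a^*_\BC$ and $\prod_{\alpha>0}\Gamma(\pair{s,\check\alpha})$ on $\fr a'^*_\BC$.
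\end{itemize}
We write $K_s',\mathbf c'$ for the objects on $\fr a'$.

\begin{lem}\label{inversion}
The function $\mathsf S(s)=\int O_1^{m_0}K'_s\,dx$ lies in $\CM'$. For all $m\in\CM$ and all $\zeta$,
\begin{equation}\label{inv}
O_\zeta^m(x)=\int_{\re s=2\rho}m(s)\frac{\mathsf S(s)}{\mathbf c'(s)}I_{\zeta,s}(x)\,ds,
\end{equation}
where $I_{\zeta,s}$ depends only on $\mathcal L_\zeta$. For each regular $s_1$, one can choose $f_1,f_2$ with $\mathsf S(s_1)\ne0$.
\end{lem}

\begin{proof}
For compactly supported $m$ we have $\int|O_1^m|e^\rho\,dx\ll\|f_1*m*f_2\|_1$. So $\mathsf S$ is entire, $W'$-invariant and bounded in vertical strips. Integration by parts shows the same for each $p\mathsf S$, so $\mathsf S\in\CM'$. It also shows that $t\mapsto\int O_1^{m_t}K_s'$ is a $W$-invariant eigenfunction of all $p(\partial_t)$. Hence
\begin{equation}\label{eigen}
\int O_1^{m_t}K_s'\,dx=m_t(s)\mathsf S(s).
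\end{equation}

The representation $L^2(G/U,\xi_U)$ is tempered, and $|m_t|\le1$ on $i\fr a^*$. So $\mathcal W^{m_t}$ is bounded in $L^2(\fr a)$. For dominant $t$ the functions $\mathcal W^{m_t}(\cdot+t)$ are supported in a fixed cone, so they are bounded in $L^1(e^\rho dy)$. By \eqref{conv}, the functions $O_1^{m_t}(\cdot+t^\flat)$ are bounded in $L^1(e^\rho dx)$.

Suppose that $\re s-\rho$ is strictly dominant, and write $\hat g(s)=\int ge^s$. By these bounds we may multiply \eqref{eigen} by $e^{-s(t)}$ and let $t\to\infty$. This gives $\mathsf S=\mathbf c'\hat g_1$. In the same way $\int\mathcal W^{m_0}K_s=\mathbf c(s)\hat g_{\mathcal W}(s)$.

Let $I_{\zeta,s}$ be the result of applying the series $\CV$ for $\mathcal L_\zeta$ to $e^{-s}$. For $\re s=2\rho$ it converges and is bounded in $s$, since each $|\mu|^2+2\pair{s,\mu}$ has real part at least $|\mu|^2$. For smooth compactly supported $m$, the identity \eqref{inv} follows from \eqref{free}, the equality $g_\zeta=g_1$, and Fourier inversion. Both sides are continuous on $\CM$, because the regular orbits are closed and $\hat g_1$ is bounded on the contour. So \eqref{inv} holds in general.

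For the last assertion we may assume that $\re s_1$ is dominant. By \eqref{radiation}, for $\re s-\rho$ strictly dominant and up to a positive constant,
$$\mathsf S(s)=\frac{\mathbf c'(s)}{\mathbf c(s)}\cdot\int_{\fr a}\mathcal W^{m_0}K_s\,dy\cdot\int_{G^\circ(\BR)}f_1(hau)\,\xi(h)|a|^{s-\rho}\,dg.$$
The first factor is holomorphic and nonzero at $s_1$, by regularity. The second is nonzero there for suitable $f_2$.

In the third factor put $s=s_1+z\rho$. The function $\xi(h)|a|^{s_1-\rho}$ is holonomic, and $a^\rho$ is a regular function vanishing exactly off $G^\circ$. By Bernstein's theorem \cite{Be}, the distribution $\xi(h)|a|^{s-\rho}$ continues meromorphically in $z$. Its leading Laurent coefficient at $z=0$ occurs in degree at most $0$, as one sees on $G^\circ$. This coefficient defines a nonzero $G(\BR)$-map from $C_c^\infty(G(\BR))$ to the dual of the spherical principal series with dominant parameter $s_1$. By Kostant's theorem \cite{Ko}, that principal series is generated by its spherical vector. So every nonzero submodule of the dual contains a spherical vector, and the leading coefficient is nonzero on some right $K$-invariant $f_1$. For this choice $\mathsf S(s_1)\ne0$.
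\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
Choose $f_1,f_2$ in Model S with $\mathsf S(s_0)\ne0$. The parameter $s_0$ is also regular for $G$. So for a generic real linear projection $\mathrm{pr}:\fr a^*\to\fr a'^*$, all the points $\mathrm{pr}(ws_0)$, $w\in W$, are regular. Choose $f_1',f_2'$ on $G'(\BR)$ so that their function $\mathsf S'$ is nonzero at all these points and so that (2) holds. This is possible because each condition is the nonvanishing of a nonzero bilinear form. Put
$$m_1(s)=\prod_{w\in W}\mathsf S'(\mathrm{pr}(ws)).$$
Then $m_1\in\CM$, and $r(m_1)=\mathsf S'm_2$ with $m_2\in\CM'$ and $m_2(s_0)\ne0$. Replace $f_2$ by $m_1*f_2$ and $f_2'$ by $(m_2\mathsf S)*f_2'$. Property (2) is preserved, and (1) follows from \eqref{inv}.
\end{proof}

\section{Bessel distributions on the open cell}\label{sec open}
In this section $F$ is a finite extension of $\mathbb Q_p$, with maximal ideal $\fr p=(\varpi)$, and $G$ is any split reductive group. For a single tempered representation the following result is due to Lapid and Mao \cite[Appendix A]{LM2}. We need it for representations which may have infinite length.

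\begin{prop}\label{open}
Let $\pi$ be an admissible representation of $G(F)$. Let $\ell^-$ be a Whittaker functional on $\pi$ for $U^-$, and let $\ell$ be a Whittaker functional on $\tilde\pi$ for $U$. If the distribution $D(f)=\pair{\ell^-,\pi(f)\ell}$ vanishes on $U^-B$, then $D=0$.
\end{prop}

\begin{proof}
We use induction on the semisimple rank; for a torus there is nothing to prove. Suppose that $D\ne0$. Passing to a subquotient, we may assume that $\ell^-$ and $\ell$ are nonzero on every nonzero subrepresentation of $\pi$ and $\tilde\pi$ respectively.

We first show that all proper Jacquet modules of $\pi$ vanish. Let $MN$ be a proper parabolic subgroup containing $TU^-$. There is a Whittaker functional $\ell_M^-$ on the unnormalized Jacquet module $\pi_N$ such that $\ell^-(zv)=\ell_M^-(zv)$ for each $v$, whenever the central element $z\in M$ contracts $N$ sufficiently. This constant term map is injective on the Jacquet module of the space of Whittaker functions, being dual to an isomorphism of Bushnell and Henniart \cite{Ma}. So $\ell_M^-$ is nonzero on every nonzero subrepresentation of $\pi_N$. The same holds for the analogous functional $\ell_M$ on $\tilde\pi_{\bar N}$, which is the contragredient of $\pi_N$. If $\pi_N\ne0$, the distribution $D_M$ they define is therefore nonzero.

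Let $m$ lie in the open cell of $M$, and let $K$ be a small congruence subgroup. For $z$ as above, $KzmK\subset U^-B$. By Casselman's formula for the asymptotics of matrix coefficients, the average of $D$ over $KzmK$ equals that of $D_M$ over $(K\cap M)zm(K\cap M)$. The latter is a finite function of $z$, so it vanishes for all $z$. Thus $D_M$ vanishes on the open cell. By induction $D_M=0$, and so $\pi_N=0$.

We now produce a nonzero proper Jacquet module. Let $Y=U^-\dot wB$ be a cell of maximal dimension meeting the support of $D$. Near $Y$ the support is contained in $Y$. Since $w\ne1$, there is a simple root $\alpha$ with $w\alpha<0$. The equivariance of $D$ under $U_\alpha$ and $U_{w\alpha}$ shows that $\alpha(t)$ takes only one value on the points $u^-\dot wtu$ of the support.

Let $K_n$ be the principal congruence subgroups. Let $MN$ be the parabolic subgroup with $N$ generated by the root groups $U_\gamma$ such that $\pair{\alpha,\check\gamma}>0$. For large $n$, let $K$ be generated by $K_n$ and the groups $U_\gamma(\pair{\alpha,\check\gamma}^{-1}\fr p^n)\subset N$. Then $K_n\subset K\subset K_{n-c}$ for a constant $c\geq1$, and $K_c$ normalizes $K$. Let $\chi_0$ be a character of $F^\times$ of conductor $\fr p^{2n}$. The commutator relations show that
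$$\chi(u^-tu)=\chi_0(\alpha(t))$$
is a character of $K$.

Take a small neighborhood of a point $\dot wt_0$ of the support. For large $n$ it contains a coset $gK$ with $D(1_{gK})\ne0$. We may take $g=u^-\dot wtu$ in the support, with $u\in K_c$. By equivariance we may then take $g=\dot wt$. If $gu_1^-t_1u_1\in gK$ lies in the support, then it lies in $Y$ with torus component $tt_1$, so $\alpha(t_1)=1$. Therefore $D$ takes the same nonzero value on $\chi(g^{-1}\cdot)^{-1}1_{gK}$. It follows that the $\chi$-eigenspace $\pi^\chi$ of $K$ is nonzero.

Let $e_\chi$ be the projector onto $\pi^\chi$. Put $z=\check\alpha(\varpi)$ and $N_l=z^{-l}(K\cap N)z^l$, and let $e_{N_l}$ denote averaging over $N_l$. An element $u\in N_1$ normalizes $K$. For $\bar u\in K\cap\bar N$, in root coordinates,
$$\chi([u,\bar u])=\chi_0\Big(1+\sum_\gamma\pair{\alpha,\check\gamma}u_\gamma\bar u_{-\gamma}\Big).$$
So $u$ fixes $\chi$ only if $u\in N_0$. Hence $e_\chi e_{N_1}e_\chi=[N_1:N_0]^{-1}e_\chi$, and the endomorphism $e_\chi\pi(z)=\pi(z)e_{N_1}$ of $\pi^\chi$ is injective. Its $l$-th power is $\pi(z^l)e_{N_l}$, and the $N_l$ exhaust $N$. So $\pi^\chi$ injects into $\pi_N$, a contradiction.
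\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec global}
We return to the notation of the introduction. If the lifted family of Satake parameters is Eisenstein, then (1) holds, because every constituent of a representation induced from a cuspidal one is automorphic \cite{La}. So we assume that it is not Eisenstein and prove (2).

\subsection{The test functions}
Let $S$ be a nonempty finite set of finite places, outside which $\pi$ is unramified and Theorem \ref{FL} applies. Let $\mathcal B$ be the tensor product of the spherical Schwartz algebra of $G(k\otimes\BR)$ with the spherical Hecke algebras at the finite places outside $S$. Define $\mathcal B'$ in the same way for $G'$. Then $r:\mathcal B\to\mathcal B'$ is a homomorphism of commutative $*$-algebras. Let $c$ be the character of $\mathcal B'$ given by $\pi$.

We define $f=f_1*f_2$ and $f'=f_1'*f_2'$ place by place.
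\begin{itemize}
\item At the real places we use the functions of Proposition \ref{real}.
\item At the finite places outside $S$ we use the unit elements.
\item At $v\in S$, we let $f_{1,v}$ and $f'_{1,v}$ be any matching functions with compact support in the open cells. We let $f_{2,v}$ and $f'_{2,v}$ be the idempotents of compact open subgroups fixing them. Since the open cells are products, any such $f'_{1,v}$ has a match.
\end{itemize}
Let $b\in\mathcal B$. Since $S$ is nonempty, only the open cells contribute to the geometric expansions. So Theorem \ref{FL} and Proposition \ref{real} give
\begin{equation}\label{RTF}
I(f_1*b*f_2)=\sum_{a\in T'(k)}O(a,f_1*b*f_2)=J(f_1'*r(b)*f_2').
\end{equation}
Here the matching extends by continuity from pure tensors at the real places to all of $\mathcal B$.

\subsection{The spectral identity}
We use the following form of the isolation theorem of \cite[Theorem 1.1 and \S3]{BLZZ}. Take an irreducible admissible representation of $G(\BA)$, spherical outside $S$, whose Satake parameters are not Eisenstein, and fix a level at $S$. Then some $b_0\in\mathcal B$ acts by $1$ on its spherical vectors and maps the vectors of that level in $L^2([G])$ into $L^2_{\mathrm{cusp}}([G])$. We apply this to a representation on which $\mathcal B$ acts by $c\circ r$, and to the level of $f_2$.

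Let $R$ denote right translation, and put $P(x)=\int_{[U]}K_{f_2}(x,u)\xi_U(u)\,du$. This function decreases rapidly, and
$$I(f_1*bb_0*f_2)=\int_{[H]}\big(R(f_1)R(b)R(b_0)P\big)\xi^{-1}.$$
The operator $R(f_1)$ maps $L^2_{\mathrm{cusp}}$ continuously to bounded functions, and $[H]$ has finite volume. So the right side is $\pair{R(b)R(b_0)P,\Theta}$ for some $\Theta\in L^2_{\mathrm{cusp}}([G])$. On $G'$ both domains of integration are compact, so there are $P',\Theta'\in L^2([G'])$ with $J(f_1'*b'*f_2')=\pair{R(b')P',\Theta'}$ for $b'\in\mathcal B'$. Thus \eqref{RTF} becomes
$$\pair{R(b)R(b_0)P,\Theta}=\pair{R(r(b))R(r(b_0))P',\Theta'},\qquad b\in\mathcal B.$$

This is an equality of matrix coefficients of two $*$-representations of $\mathcal B$. By the spectral theorem, it still holds when the action of $b$ is replaced on both sides by the projector onto the eigenspace for $c\circ r$. The map $r$ is injective on parameters. At the finite places this follows from $r(h_\lambda)=h'_{\lambda^\flat}$. At the real places it holds because the dominant chamber of $G'$ lies in that of $G$. So the eigenspace in $L^2([G'])$ is the $c$-eigenspace of $\mathcal B'$. At each level it is a finite dimensional space of square integrable automorphic forms. Expanding in orthonormal bases gives \eqref{identity}.

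\subsection{Nonvanishing}
Regard the right side of \eqref{identity} as a distribution $D$ in the variable $f'_S\in C_c^\infty(G'(k_S))$, now with arbitrary support. We claim that $D\ne0$.

Bessel distributions of inequivalent representations of $G'(k_S)$ are linearly independent, so it suffices to consider the terms with $\pi'\simeq\pi$. The Whittaker period for the opposite unipotent subgroup is a translate of the usual one by a rational Weyl element. By uniqueness of Whittaker models, these terms are therefore nonnegative multiples of a single product of local Bessel distributions. The multiple for $\pi$ itself is positive, and the factors at the real places are nonzero by Proposition \ref{real}(2). This proves the claim.

Fix a pure tensor $f'_S$ with $D(f'_S)\neq0$. As a function of the component at one place $v\in S$, the distribution $D$ is of the kind considered in Proposition \ref{open}, because the $c$-eigenspace is finite dimensional at each level. So we can replace $f'_v$ by a function supported in the open cell while keeping $D(f'_S)\ne0$. We do this for each $v\in S$ in turn, and then choose matching functions $f_v$.

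Now \eqref{identity} shows that $I_\Pi(f)\ne0$ for some cuspidal representation $\Pi$ on which $\mathcal B$ acts by $c\circ r$. By the definition of $I_\Pi$, both the Whittaker period and the $(H,\xi)$-period are nonzero on $\Pi$. This completes the proof of Theorem \ref{main}.\qed

\end{document}
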